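\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\allowdisplaybreaks

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\bH}{\mathbf{H}}
\newcommand{\bP}{\mathbf{P}}
\newcommand{\bx}{\mathbf{x}}
\newcommand{\be}{\mathbf{e}}
\newcommand{\eps}{\varepsilon}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\DeclareMathOperator{\dist}{dist}
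\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\Span}{Span}

\begin{document}

\title[Ancient solutions asymptotic to two planes]{Ancient solutions of Lagrangian mean curvature flow asymptotic to two planes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We classify the ancient, zero-Maslov solutions of Lagrangian mean curvature flow in $\CC^n$, with bounded area ratios and bounded angle, which have a blow-down consisting of two planes with different Lagrangian angles. Apart from static pairs of planes, they are the products of a Euclidean factor with the grim reaper or with a Joyce--Lee--Tsui translator. The planes may meet in any dimension, and the flow is not assumed to be exact or almost calibrated. In $\CC^2$ this determines all non-static ancient solutions with bounded angle and entropy less than $3$.
\end{abstract}

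\maketitle

\section{Introduction}

The programme of Thomas--Yau \cite{TY} and Joyce \cite{Joyce} aims to decompose a zero-Maslov Lagrangian in a Calabi--Yau manifold into special Lagrangians by running the mean curvature flow through its singularities. By work of Neves \cite{Neves}, a tangent flow at such a singularity is a finite union of special Lagrangian cones. The way in which the singularity forms is only visible at smaller scales, where one sees ancient solutions in $\CC^n$. One is thus led to classify ancient solutions in terms of their blow-downs at $-\infty$.

If a blow-down carries a single Lagrangian angle, the solution is static. The first case in which the flow can move is that of two planes with different angles. For transverse planes, Lambert--Lotay--Schulze \cite{LLS} showed that an exact, almost calibrated solution is a pair of planes. For planes meeting along a line, Lotay--Schulze--Sz\'ekelyhidi \cite[Theorem 1.1]{LSS} proved that an exact solution, almost calibrated if $n\geq3$, is a translator. They asked whether the examples of Joyce--Lee--Tsui \cite{JLT} are the only non-trivial ones. Our main result is a complete classification, for planes in any relative position and with neither of these hypotheses. The definitions are in Section~\ref{s:prelim}.

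\begin{theorem}\label{thm:main}
Let $\cM$ be a smooth, properly immersed, ancient, zero-Maslov Lagrangian mean curvature flow in $\CC^n$, $n\geq2$, with uniformly bounded area ratios and Lagrangian angle. Suppose that one blow-down of $\cM$ consists of two multiplicity one Lagrangian subspaces $P_1,P_2$ with Lagrangian angles $\theta_1\neq\theta_2$ in $\RR$. Let $m=\dim(P_1\cap P_2)\in\{0,\dots,n\}$. Then one of the following holds.
\begin{enumerate}
\item $\cM$ is the static union of a translate of $P_1$ and a translate of $P_2$.
\item We have $m\geq1$ and, up to a unitary transformation, a translation and a parabolic rescaling, $\cM$ is the translator $\Sigma\times\RR^{m-1}\subset\CC^{n-m+1}\times\CC^{m-1}$. Here $\Sigma$ is a Joyce--Lee--Tsui translator \eqref{eq:JLT} if $m<n$, and the grim reaper if $m=n$.
\end{enumerate}
\end{theorem}

\begin{remark}
The angles are real numbers, so $P_1=P_2$ is allowed. In that case the blow-down is, as a measure, a plane of multiplicity two. Exactness is a consequence of the theorem, and so is the almost calibrated condition in case (2) with $m<n$. With three or more planes the flow need not translate, as one sees by taking products of $\RR^{n-1}$ with the ancient curves of Angenent--You \cite{AY}.
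\end{remark}

The hypothesis on the blow-down is automatic for non-static flows of low entropy.

\begin{corollary}\label{cor:entropy}
For each $n\geq2$ there is $\delta_n>0$, with $\delta_2=1$, such that the following holds. A smooth, properly immersed, ancient, zero-Maslov Lagrangian mean curvature flow in $\CC^n$ with bounded Lagrangian angle and entropy less than $2+\delta_n$ is either static or one of the translators in Theorem~\ref{thm:main}(2).
\end{corollary}

Besides \cite{LSS}, the closest earlier result is the recent theorem of Yuan \cite{Yuan}. He classifies exact, almost calibrated translators whose spatial blow-down is a pair of planes meeting along a line. When $n\geq4$ and the angles differ, he also assumes that $|\bH|$ is uniformly continuous. His proof uses Floer theory, following the uniqueness theorem of Imagi--Joyce--Oliveira dos Santos \cite{IJO} for expanders and Lawlor necks. For expanders see also Lotay--Neves \cite{LN}, and for the stationary problem with transverse planes see Li--Wang \cite{LW}. Our proof uses neither these results nor Floer theory, and needs no assumption on $\bH$. For curves, ancient solutions with higher multiplicity blow-downs are classified by Choi--Seo--Su--Zhao \cite{CSSZ}.

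The proof has three steps. The first is to exclude small necks between the two planes in a blow-down sequence. Earlier ways of separating the planes \cite{Neves,LLS,LSS,CQZ} rely on exactness or rationality. We prove instead a local regularity result, Theorem~\ref{thm:sheeting}: weak convergence to any number of multiplicity one planes with distinct angles is smooth convergence. It follows the excess decay scheme of Allard \cite{Allard}, Brakke \cite{Brakke} and Kasai--Tonegawa \cite{KT}, with the excess measured in $\CC^n\times\RR$, where the extra coordinate $\theta$ makes the planes disjoint.

The second step shows that $\cM$ splits and translates. Here we build on two ideas of \cite{LSS}: one studies the coordinate functions as solutions of the heat equation by means of a three annulus lemma, and a point of density two forces the flow to be planar. We use a quantitative form of the latter. The two sheets always come within a bounded distance of each other, and this gives a polynomial rate of convergence to the blow-down.

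The third step identifies the translator. The characteristic angles of the planes and $|\theta_2-\theta_1|$ add up to $\mu\pi$ for an integer $\mu\geq1$. We exclude $\mu\geq2$ with a weighted version of the calibrations which Nance \cite{Nance} introduced for the angle criterion. When $\mu=1$, the model translator determines a path of Lagrangian planes parametrised by $\theta$. We show that a weighted squared distance to this moving plane is a subsolution on \emph{every} translator whose angle lies in the right interval (Proposition~\ref{prop:subsolution}). Uniqueness then follows from the maximum principle.

\section{Preliminaries}\label{s:prelim}

We collect here our conventions and the facts about blow-downs and translators that are used later.

\subsection{Graded flows}
Let $J$ be the complex structure of $\CC^n$ and $\Omega=dz_1\wedge\dots\wedge dz_n$.

\begin{definition}
A \emph{graded flow} in an open set $U\subset\CC^n\times\RR$ is a proper immersion $(\bx,t):\cM\to U$ of an $(n+1)$-manifold without boundary, together with a smooth function $\theta:\cM\to\RR$, subject to the following conditions. The function $t$ is a submersion, its level sets $L_t$ are Lagrangian and move with normal velocity $\bH$, and $\Omega|_{L_t}=e^{i\theta}\,d\mathrm{Vol}$ for a suitable orientation. The flow is \emph{$\Lambda$-bounded} if $|\theta|\leq\Lambda$ and each $L_t$ has area at most $\Lambda r^n$ in each ball of radius $r$. It is \emph{ancient} if $U=\CC^n\times(-\infty,T)$.
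\end{definition}

The flows in Theorem~\ref{thm:main} are the $\Lambda$-bounded ancient graded flows. Functions, subsets and areas are always taken on $\cM$, that is, sheet by sheet. We write $\int$ for integrals over $L_t$ and $\iint$ for spacetime integrals. Let $\Box=\partial_t-\Delta$, with $\partial_t$ the derivative along the normal motion. Then
\[
\bH=J\nabla\theta,\qquad \Box\theta=0,\qquad \Box\varphi=\varphi_t-\tr_{TL_t}D^2\varphi
\]
for ambient functions $\varphi$. For $f$ with compact spatial support,
\begin{equation}\label{eq:ddt}
\frac{d}{dt}\int f=\int\big(\Box f-|\bH|^2f\big).
\end{equation}

Let $\nu_t$ be the push-forward of the area measure of $L_t$ to $\CC^n\times\RR$ under $(\bx,\theta)$. The next lemma is a version of \cite[Proposition 5.1]{Neves}.

\begin{lemma}\label{lem:compact}
Let $\cM^i$ be $\Lambda$-bounded graded flows in $B\times I$, where $B$ is a ball or $\CC^n$ and $I$ is an open interval. Suppose that $\iint|\bH|^2\to0$ on compact sets. Along a subsequence, $\nu^i_t$ converges locally uniformly in $t$ to a measure $\nu$ independent of $t$. For almost all $a<b$, the part of $\nu$ in $\{a<\theta<b\}$ projects to the weight of a stationary integral varifold. If this part is concentrated on $\{\theta=\bar\theta\}$, the tangent planes of the varifold are Lagrangian with angle $\bar\theta$ modulo $\pi$.
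\end{lemma}

\begin{proof}
For test functions $g(\theta)$ and $\varphi(\bx)$ we have
\[
\frac d{dt}\int g\varphi=\int\Big(g\langle\bH,D\varphi\rangle-g'\langle\nabla\theta,\nabla\varphi\rangle-(g+g'')|\bH|^2\varphi\Big).
\]
This tends to zero in $L^1_{\rm loc}(I)$, which gives the first claim. Passing to a subsequence, fix a time at which $\int|\bH|^2\to0$ locally. By the coarea formula, along a further subsequence the area of $\{\theta=c\}$ tends locally to zero for almost every $c$. The first variation of $\{a<\theta<b\}$ then tends to zero, and Allard's integral compactness theorem \cite{Allard} applies. For the last claim, the functions $|\omega|_T|$ and $|\Im(e^{-i\bar\theta}\Omega)(T)|$, with $\omega$ the K\"ahler form, are continuous in the unoriented plane $T$, and their integrals tend to zero.
\end{proof}

\subsection{Rescalings}
We write $\cM^r$ for the image of $\cM$ under $(\bx,t)\mapsto(\bx/r,t/r^2)$. Let
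\[
\rho_{\bx_0,t_0}=(4\pi(t_0-t))^{-n/2}e^{-|\bx-\bx_0|^2/4(t_0-t)},\qquad\rho=\rho_{0,0}.
\]
The \emph{entropy} of a flow is the supremum of all the integrals $\int_{L_t}\rho_{\bx_0,t_0}$. We use Huisken's monotonicity formula \cite{Huisken} in the form of \cite[Proposition A.3]{LSS}. On a $\Lambda$-bounded flow in $\CC^n$, let $f\geq0$ be smooth, and let $f$ and $|\Box f|/(1+|\bH|^2)$ have polynomial growth. Then for $t_1<t_2<t_0$,
\begin{equation}\label{eq:mono}
\int_{L_{t_2}}f\rho_{\bx_0,t_0}+\int_{t_1}^{t_2}\!\!\int\bigg(f\Big|\bH-\frac{(\bx-\bx_0)^\perp}{2(t-t_0)}\Big|^2-\Box f\bigg)\rho_{\bx_0,t_0}\leq\int_{L_{t_1}}f\rho_{\bx_0,t_0}.
\end{equation}
As $t_2\nearrow t_0$, the first term tends to the sum of the values of $f$ at the points of $\cM$ over $(\bx_0,t_0)$.

We also use White's regularity theorem \cite{White}: smooth proper flows whose Gaussian density ratios in a region are at most $1+\eps(n)$ satisfy uniform interior curvature estimates there. In particular, smooth flows which converge as measures to a static multiplicity one plane converge smoothly.

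Let $\cM$ be ancient and $\Lambda$-bounded, and let $r_i\to\infty$. By \eqref{eq:mono} with $f=1$ and $f=\theta^2$, the flows $\cM^{r_i}$ satisfy $\iint(|\bH|^2+|\bx^\perp|^2)\to0$ on compact subsets of $\{t<0\}$. A limit $\nu$ given by Lemma~\ref{lem:compact} is a \emph{blow-down} of $\cM$. The varifolds in that lemma are now cones. The Gaussian area of a non-zero stationary integral cone equals its density, which is at least $1$, with equality only for a multiplicity one plane. So, as in \cite{Neves,LLS}, a blow-down consists of finitely many cones, each carrying its own angle.

\subsection{Set-up}\label{ss:setup}
In Sections~\ref{s:heat} and~\ref{s:unique}, $\cM$ is as in Theorem~\ref{thm:main}, with $\theta_1<\theta_2$. After a time translation, $T>0$.

\begin{lemma}\label{lem:setup}
For every continuous $g$ and every $(\bx_0,t_0)$,
\begin{equation}\label{eq:limit}
\lim_{t\to-\infty}\int_{L_t}g(\theta)\rho_{\bx_0,t_0}=g(\theta_1)+g(\theta_2).
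\end{equation}
Every blow-down consists of two multiplicity one subspaces with angles $\theta_1,\theta_2$, the entropy is $2$, and $\theta_1\leq\theta\leq\theta_2$ on $\cM$.
\end{lemma}

\begin{proof}
If $g\geq0$ is smooth and convex, the integral is monotone by \eqref{eq:mono}, and its limit can be computed along the given blow-down sequence. Differences of such $g$ are dense in $C^0([-\Lambda,\Lambda])$, so \eqref{eq:limit} holds. Hence every blow-down consists of two cones of density one, with angles $\theta_1,\theta_2$. The other claims follow from \eqref{eq:mono}, taking $g=1$ and then a convex $g\geq0$ with zero set $[\theta_1,\theta_2]$.
\end{proof}

\subsection{Translators}\label{ss:JLT}
On $\CC^k\times\CC$ we use coordinates $(z,\zeta)$ with $\zeta=s+iw$, and we put $\be=\partial_s$. A connected Lagrangian $L$ satisfies the translator equation $\bH=\be^\perp$ exactly when $\theta+w$ is constant. A function on $L$ then defines a function on the flow $L+t\be$, and $-\Box$ becomes
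\[
\cL=\Delta+\langle\nabla s,\nabla\,\cdot\,\rangle,\qquad\text{with}\qquad\cL z_j=\cL w=\cL\theta=0,\quad\cL s=1.
\]

Given $a_1,\dots,a_k>0$, define functions of $\tau\in\RR$ by
\begin{gather*}
q=|\tau|\Big(e^{\tau^2}\prod_j(1+a_j\tau^2)-1\Big)^{-1/2},\qquad r_j=(a_j^{-1}+\tau^2)^{1/2},\\
\vartheta=\int_{-\infty}^\tau q,\qquad\phi_j=\int_{-\infty}^\tau\frac q{r_j^2},\qquad\gamma_j=r_je^{-i\phi_j}.
\end{gather*}
Up to a rigid motion, the translator of \cite[Corollary I]{JLT} is
\begin{equation}\label{eq:JLT}
\Sigma=\Big\{\Big(x_1\gamma_1(\tau),\dots,x_k\gamma_k(\tau),\tfrac12(\tau^2-|x|^2)-i\vartheta(\tau)\Big):x\in\RR^k,\ \tau\in\RR\Big\}.
\end{equation}
It is a properly embedded copy of $\RR^{k+1}$ with $\bH=\be^\perp$ and angle $\vartheta$. For $k=0$ the formula gives the grim reaper. By \cite[Theorem D]{JLT}, the map $(a_j)\mapsto(\phi_j(+\infty))$ is a bijection from $(0,\infty)^k$ onto the set of positive $k$-tuples with sum less than $\pi$.

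Define $\psi\in(0,\pi)$ by $\cot\psi=-\tau/q$. Differentiating $\sin^{-2}\psi=e^{\tau^2}\prod(1+a_j\tau^2)$ gives $d\psi/d\tau=q(1+\sum r_j^{-2})$. Hence $\psi=\vartheta+\sum\phi_j$, and $\vartheta(+\infty)=\pi-\sum\phi_j(+\infty)$. We will regard all of these as functions of $\vartheta$. With primes denoting $d/d\vartheta$,
\begin{equation}\label{eq:ODE}
\begin{gathered}
(\tfrac12\tau^2)'=-\cot\psi,\qquad\phi_j'=r_j^{-2},\qquad\psi'=1+\sum_lr_l^{-2},\\
\bar\gamma_j\gamma_j'=-\frac{e^{i\psi}}{\sin\psi},\qquad\gamma_j''=\frac{\psi'-r_j^{-2}}{r_j^2\sin^2\psi}\,\gamma_j .
\end{gathered}
\end{equation}

\section{The sheeting theorem}\label{s:sheeting}

The goal of this section is the following local result. The planes in it may intersect in any way, and may coincide.

\begin{theorem}\label{thm:sheeting}
In Lemma~\ref{lem:compact}, let $n\geq2$ and suppose that $\nu$ is the area measure of $\bigcup_{j=1}^NP_j\times\{\theta_j\}$, where the $P_j$ are affine planes and the $\theta_j$ are pairwise distinct. Then on each compact subset of $B\times I$, for large $i$, the manifold $\cM^i$ is a disjoint union of $N$ sheets. The $j$-th sheet is a graph converging smoothly to $P_j$, and $\theta\to\theta_j$ on it.
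\end{theorem}

\subsection{The excess}
Fix $N$, $\Lambda$ and $\kappa\in(0,\frac1{10})$, and let $Q_r=B_r\times(-r^2,r^2)$. A \emph{configuration} $\bP$ is a list of affine Lagrangian planes $P_1,\dots,P_N$ with real Lagrangian angles $\theta_j$ which are at least $3\kappa$ apart. For each $j$ choose affine unitary coordinates $x_j+iy_j\in\RR^n+i\RR^n$, centred at the point of $P_j$ nearest to the origin, in which $P_j=\{y_j=0\}$ and $e^{-i\theta_j}\Omega$ is the standard holomorphic volume form. On a graded flow in $Q_1$ put
\[
d=\min\Big\{1,\ \dist\Big((\bx,\theta),\bigcup_jP_j\times\{\theta_j\}\Big)\Big\},\qquad S_j=\{|\theta-\theta_j|<\kappa,\ |y_j|<\kappa\}.
\]
The \emph{excess} and the \emph{height} are
\[
\cE(\cM,\bP)=\iint_{Q_1}\big(|\bH|^2+d^2\big),\qquad\cY(\cM,\bP)=\sum_j\iint_{Q_1\cap S_j}|y_j|^2\leq\cE(\cM,\bP).
\]
When $j$ is fixed we drop it from $P_j,x_j,y_j$, and we write $dx=dx^1\wedge\dots\wedge dx^n=\cJ\,d\mathrm{Vol}$ on $L_t$. On $S_j$ we have
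\begin{equation}\label{eq:linalg}
\begin{gathered}
|\theta-\theta_j|\leq C|\nabla y|,\qquad0\leq1-\cJ\leq C|\nabla y|^2,\\
\langle\nabla x^a,\nabla x^b\rangle=\delta_{ab}-\langle\nabla y^a,\nabla y^b\rangle.
\end{gathered}
\end{equation}
The identity holds because an orthonormal frame of a Lagrangian plane is unitary. The inequalities are trivial unless $|\nabla y|$ is small. In that case the tangent plane is a small graph over $P$, and it is positively oriented because $|\theta-\theta_j|<\kappa$.

From here to the end of Lemma~\ref{lem:blowup} we consider $\Lambda$-bounded graded flows $\cM^i$ in $Q_1$ and configurations $\bP^i$ with
\begin{equation}\label{eq:seq}
\cE(\cM^i,\bP^i)\leq\eps_i^2,\qquad0<\eps_i\to0.
\end{equation}
We pass to a subsequence along which Lemma~\ref{lem:compact} applies and each $P^i_j\times\{\theta^i_j\}$ either converges or leaves every compact set. By the constancy theorem, $\nu$ is the sum of the limit planes with constant integer multiplicities $m_j\geq0$. The letter $K$ denotes an arbitrary compact subset of $Q_1$. For each $\sigma>0$, the area of $L^i_t\cap K\cap\{d\geq\sigma\}$ tends to zero uniformly in $t$. Terms $o(\eps_i^2)$ may depend on $\sigma$, while constants $C$ do not unless this is indicated.

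The Michael--Simon inequality \cite{MS} for $f^2$, together with H\"older's inequality, gives
\begin{equation}\label{eq:MS}
\int f^2\leq C\,\mathrm{Area}(\{f\neq0\})^{2/n}\int\big(|\nabla f|^2+|\bH|^2f^2\big)
\end{equation}
for compactly supported Lipschitz functions $f$ on $L_t$.

\begin{lemma}\label{lem:bad}
For each $\sigma>0$, the spacetime measure of $K\cap\{d\geq\sigma\}$ is $o(\eps_i^2)$.
\end{lemma}

\begin{proof}
Let $f=\varphi\,(d-\sigma/2)_+$, where $\varphi$ is a cutoff equal to $1$ on $K$. Since $|\nabla d|\leq1+|\bH|$, and $d>\sigma/2$ where $f\neq0$, we have $|\nabla f|^2+|\bH|^2f^2\leq C_\sigma(|\bH|^2+d^2)$. The area of $\{f\neq0\}$ tends to zero uniformly in $t$. Now integrate \eqref{eq:MS} in time.
\end{proof}

Fix an even cutoff $0\leq\xi\leq1$ supported in $(-1,1)$ and equal to $1$ on $[-\frac12,\frac12]$. For $0<\sigma<\kappa/2$ let
\[
\chi_j=\xi\big((\theta-\theta_j)/\kappa\big)\,\xi\big(|y_j|/2\sigma\big).
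\]
Near a point with $d<\sigma$, one of the $\chi_j$ equals $1$ and the others vanish. Moreover $S_j\cap\{\chi_j\neq1\}\subset\{d\geq\sigma\}$. For $\chi=\chi_j$ we have
\[
|\nabla\chi|\leq C_\sigma(1+|\bH|)1_{\{d\geq\sigma\}},\qquad|\Box\chi|\leq C|\bH|^2+C_\sigma(1+|\bH|)1_{\{d\geq\sigma\}}.
\]
Lemma~\ref{lem:bad} and the Cauchy--Schwarz inequality therefore give
\begin{equation}\label{eq:chi}
\iint_K|\nabla\chi|=o(\eps_i^2),\qquad\iint_K|\Box\chi|\leq C\eps_i^2+o(\eps_i^2).
\end{equation}
Let $G$ be an ambient function, bounded in $C^2$ uniformly in $i$, which vanishes on $P\times\RR$ and is such that $\chi G$ is supported in $K$. Then $|G|\leq C\sigma$ on the support of $\chi$. Applying \eqref{eq:ddt} to $\chi G$ and using \eqref{eq:chi}, we obtain, uniformly in $t_*$,
\begin{equation}\label{eq:G}
\bigg|\int_{L_{t_*}}\chi G-\iint_{t<t_*}\chi\,\Box G\bigg|\leq C\sigma\eps_i^2+o(\eps_i^2).
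\end{equation}

\subsection{An energy estimate}
We next show that the height controls the excess, up to a negligible error.

\begin{proposition}\label{prop:energy}
There is $C=C(K,n,N,\kappa)$ such that
\[
\iint_K\big(|\bH|^2+d^2\big)+\sum_j\iint_{K\cap S_j}|\nabla y_j|^2\leq C\,\cY(\cM^i,\bP^i)+o(\eps_i^2).
\]
\end{proposition}

\begin{proof}
Let $\varphi\geq0$ be an ambient cutoff in $Q_1$, equal to $1$ on $K$.

\emph{Step 1: the tilt.} For $G=\varphi^2|y|^2$ we have $\Box G\leq C|y|^2-\varphi^2|\nabla y|^2$. Thus \eqref{eq:G} gives
\begin{equation}\label{eq:tilt}
\sup_t\int\chi\varphi^2|y|^2+\iint\chi\varphi^2|\nabla y|^2\leq C\cY+C\sigma\eps_i^2+o(\eps_i^2).
\end{equation}
Since $\sigma$ is arbitrary, this and Lemma~\ref{lem:bad} prove the required bound for $|\nabla y_j|^2$. The bound for $d^2$ follows from \eqref{eq:linalg} and Lemma~\ref{lem:bad}.

\emph{Step 2: the degree.} Let $B'\subset P$ be a ball with radius bounded below and $I'$ an interval, such that $B'\times I'$ lies in a fixed compact subset of $Q_1$. Let $g(x,t)$ be the sum of $\chi\operatorname{sign}\cJ$ over the points of $L_t$ above $x$. We claim that for small $\sigma$,
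\begin{equation}\label{eq:degree}
\int_{I'}\int_{B'}|g-m_j|\,dx\,dt=o(\eps_i^2).
\end{equation}
Write $g=\int_0^1g_c\,dc$, where the integer $g_c$ is the degree of the projection of $\{\chi>c\}$. Let $p=p(c,t)$ be the area of the part of $\{\chi=c\}$ above $B'$. By the coarea formula and \eqref{eq:chi}, $\iint p\,dc\,dt=o(\eps_i^2)$. For regular values $c$ the total variation of $g_c$ in $B'$ is at most $p$. The Poincar\'e inequality gives an integer $m'$, a median of $g_c$, with $\|g_c-m'\|_{L^1(B')}\leq Cp$.

Take a bump function $\varphi'(x)$ on $B'$ with integral $1$. Each term of the constant form $\Re(e^{-i\theta_j}\Omega)-dx$ contains a factor $dy^a$, so this form has a primitive of size $O(|y|)$. By Stokes' theorem,
\[
\bigg|\int_{B'}\varphi'g_c\,dx-\int_{\{\chi>c\}}\varphi'\cos(\theta-\theta_j)\bigg|\leq C\sigma(1+p).
\]
The second integral tends to $m_j$ uniformly in $c$ and $t$. Hence $|m'-m_j|\leq Cp+C\sigma+o(1)$. The left side is an integer, so for small $\sigma$ and large $i$ it is at most $2Cp$. Thus $\|g_c-m_j\|_{L^1(B')}\leq Cp$, and \eqref{eq:degree} follows.

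\emph{Step 3: the mean curvature.} By \eqref{eq:ddt} and Lemma~\ref{lem:bad},
\[
\iint\varphi|\bH|^2=\iint\Box\varphi=\sum_j\iint\chi_j\Box\varphi+o(\eps_i^2).
\]
Fix $j$ and let $\varphi_0(x,y,t)=\varphi(x,0,t)$. For small $\sigma$, \eqref{eq:G} with $G=\varphi-\varphi_0$ lets us replace $\varphi$ by $\varphi_0$ in the $j$-th term, at a cost of $C\sigma\eps_i^2+o(\eps_i^2)$. If $\varphi_0\not\equiv0$, its restriction to $P\times\RR$ is supported in a set $B'\times I'$ as in Step 2. The function $f=(\varphi_0)_t-\Delta_x\varphi_0$ has integral zero over $B'\times I'$. By \eqref{eq:linalg} we have $\Box\varphi_0=f\cJ+O(|\nabla y|^2)$, so for a larger compact set $K'$,
\[
\bigg|\iint\chi\,\Box\varphi_0\bigg|\leq\bigg|\int_{I'}\int_{B'}(g-m_j)f\,dx\,dt\bigg|+C\iint_{K'\cap S_j}|\nabla y|^2\leq C\cY+o(\eps_i^2).
\]
As $\sigma$ is arbitrary, the proof is complete.
\end{proof}

\subsection{Decay of the excess}
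On a plane of multiplicity one, the normalised height converges strongly to a solution of the linearised equation.

\begin{lemma}\label{lem:blowup}
Suppose that $P_j^i$ meets $B_{1/8}$ and that $m_j=1$. Fix a small $\sigma$ and let $v_i=y/\eps_i$. There is an $\RR^n$-valued solution $v(x,t)$ of the heat equation on $Q_{1/2}\subset\RR^n\times\RR$, with $\|v\|_{L^2}\leq1$ and $D_xv$ symmetric, such that along a subsequence
\[
\iint_{\{(x,t)\in Q_{1/4}\}}\chi^2\,|v_i-v(x,t)|^2\to0 .
\]
\end{lemma}

\begin{proof}
In this proof constants may depend on $\sigma$, and we work above $Q_{1/2}$. Let $\bar v_i(x,t)$ be the sum of $\chi v_i\operatorname{sign}\cJ$ over the points above $(x,t)$. By Stokes' theorem, \eqref{eq:chi} and \eqref{eq:tilt},
\[
\int\|\bar v_i(\cdot,t)\|_{BV}\,dt\leq C\iint\big(\chi|v_i|+|\nabla(\chi v_i)|\big)\leq C .
\]
For a test function $\varphi(x)$,
\[
\frac d{dt}\int\chi y\varphi=\int\chi y\,(\partial_t+\Delta)\varphi+\int\varphi\big(y\,\Box\chi-2\langle\nabla\chi,\nabla y\rangle-|\bH|^2\chi y\big),
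\]
and $(\partial_t+\Delta)\varphi=\Delta_x\varphi+O(|\nabla y|^2+|\bH|)$. It follows that
\begin{equation}\label{eq:approxheat}
\frac d{dt}\int\chi v_i\varphi=\int\chi v_i\,\Delta_x\varphi+O(\eps_i)\qquad\text{in }L^1(dt).
\end{equation}
By \eqref{eq:linalg} we also have $\int\chi v_i\varphi-\int\bar v_i\varphi\,dx=O(\eps_i)$ in $L^1(dt)$. So for each $\varphi$ the functions $t\mapsto\int\bar v_i\varphi\,dx$ are precompact in $L^1$. Mollifying in $x$ and using the $BV$ bound, we find a subsequence with $\bar v_i\to v$ in $L^1_{\rm loc}$. By \eqref{eq:approxheat}, $v$ solves the heat equation. Integrating $\chi\varphi\,\omega\wedge\iota_{\partial_a}\iota_{\partial_b}dx=0$ by parts and using \eqref{eq:chi}, we get $\int(\bar v_i^a\partial_b\varphi-\bar v_i^b\partial_a\varphi)\,dx\to0$ in $L^1(dt)$. Thus $D_xv$ is symmetric.

Let $n_i(x,t)$ be the number of points of $\{\chi>0\}$ above $(x,t)$. We have $n_i\geq g$, and $g\to1$ in $L^1$ by \eqref{eq:degree}. The area formula and $m_j=1$ give $\limsup\iint n_i\,dx\,dt\leq|Q_{1/2}|$. Hence $n_i\to1$ in $L^1$. So outside a subset of $\{\chi>0\}$ whose measure tends to zero, we have $n_i=1$, $\chi=1$ and $\cJ>\frac12$, and there $v_i=\bar v_i(x,t)$. Therefore $v_i-v(x,t)\to0$ locally in measure on $\{\chi>0\}$, and $\|v\|_{L^2}\leq1$ by Fatou's lemma.

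It remains to show that $\chi^2|v_i|^2$ is uniformly integrable. Let $f=\chi\varphi\,(|v_i|-A)_+$, with $\varphi$ a cutoff and $A$ large. By \eqref{eq:tilt}, the area of $\{f\neq0\}$ is at most $CA^{-2}+o(1)$, uniformly in $t$. Since $|v_i|\leq\eps_i^{-1}$ on the support of $\chi$, we have $\iint(|\nabla f|^2+|\bH|^2f^2)\leq C$. Now \eqref{eq:MS} gives $\limsup_i\iint f^2\leq CA^{-4/n}$.
\end{proof}

We say that $(\cM,\bP)$ has \emph{unit density} if, whenever $P_j$ meets $B_{1/2}$, the area of $L_0\cap B_{3/4}\cap\{|\theta-\theta_j|<\kappa\}$ lies between $\frac12$ and $\frac32$ times that of $P_j\cap B_{3/4}$.

\begin{proposition}\label{prop:decay}
There are $\eta\in(0,\frac1{20})$ and $\eps_0,C_0>0$ with the following property. Let $\cM$ be a $\Lambda$-bounded graded flow in $Q_1$. Suppose that $(\cM,\bP)$ has unit density, that the angles of $\bP$ are at least $4\kappa$ apart, and that $\cE(\cM,\bP)\leq\eps^2$ with $0<\eps\leq\eps_0$. Then there is a configuration $\bP'$ with $|\theta_j'-\theta_j|\leq C_0\eps$ such that $(\cM^\eta,\eta^{-1}\bP')$ has unit density and excess at most $\eps^2/4$.
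\end{proposition}

\begin{proof}
It is enough to verify the conclusion along a subsequence of any sequence as in \eqref{eq:seq} satisfying the hypotheses, with $\eta$ and $C_0$ independent of the sequence. We leave unchanged the planes which miss $B_{1/8}$. For the others, unit density gives $m_j=1$. We take $v$ from Lemma~\ref{lem:blowup} and set
\[
P_j'=\{y=\eps_i(v(0,0)+D_xv(0,0)x)\},\qquad\theta_j'=\theta_j+\tr\arctan(\eps_iD_xv(0,0)).
\]
This plane is Lagrangian. Interior estimates for the heat equation give $|\theta_j'-\theta_j|\leq C_0\eps_i$, and $|v-v(0,0)-D_xv(0,0)x|\leq C\eta^2$ on $Q_{2\eta}$.

Consider the pair $(\cM^i,\bP')$ rescaled by $(2\eta)^{-1}$. Its excess is at most $C_\eta\eps_i^2$. The unchanged planes contribute nothing to its height. For the others, the domain of integration lies in $\{\chi_j=1\}\cup\{d\geq\sigma\}$. By Lemmas~\ref{lem:bad} and~\ref{lem:blowup} and the area bound, the height is at most
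\[
(2\eta)^{-n-4}\big(C\eta^{n+2}\eta^4+o(1)\big)\eps_i^2=(C\eta^2+o(1))\eps_i^2.
\]
Proposition~\ref{prop:energy} for the rescaled pairs, with $K=\overline{Q}_{1/2}$, shows that the excess at scale $\eta$ is at most $(C\eta^2+o(1))\eps_i^2$, where $C$ is independent of $\eta$. We choose $\eta$ with $C\eta^2<\frac14$. Finally, a plane $P_j'$ which meets $B_{\eta/2}$ has $m_j=1$. Since $\nu^i_0\to\nu$, the new pair has unit density for large $i$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:sheeting}]
Choose $\kappa$ so that the $\theta_j$ are at least $5\kappa$ apart. Let $p_i\in\cM^i$ lie over a compact subset of $B\times I$. Translate $p_i$ to the spacetime origin and rescale by a fixed factor, so that the flows are defined in $Q_2$. With the corresponding configurations, the flows have excess at most $\eps_i^2\to0$, and unit density for large $i$.

Once $2C_0\eps_i<\kappa/2$ and $\eps_i\leq\eps_0$, Proposition~\ref{prop:decay} can be iterated indefinitely. At scale $\eta^l$ it gives a configuration with excess at most $4^{-l}\eps_i^2$, whose angles are within $2C_0\eps_i$ of the $\theta_j$. Fix $i$ and let $l\to\infty$. Since $\cM^i$ is smooth at $p_i$, we conclude that $\min_j|\theta(p_i)-\theta_j|\leq2C_0\eps_i$.

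Thus $\min_j|\theta-\theta_j|\to0$ locally uniformly. On a relatively compact region, for large $i$, the sets $\{|\theta-\theta_j|<\kappa\}$ are therefore open and closed in $\cM^i$. Each is a smooth proper flow converging as measures to a multiplicity one plane, and White's theorem completes the proof.
\end{proof}

\section{The heat equation along the flow}\label{s:heat}

We return to the set-up of \S\ref{ss:setup} and show that $\cM$ is planar or a translator. By Lemma~\ref{lem:setup} and Theorem~\ref{thm:sheeting}, every sequence $\cM^{r_i}$ with $r_i\to\infty$ has a subsequence which, on compact subsets of $\{t<0\}$, consists of two sheets converging smoothly to subspaces $\bar P_1,\bar P_2$.

\subsection{Three annulus lemma}
This subsection adapts \cite[Section 3]{LSS}, which in turn draws on Simon \cite{Simon} and Colding--Minicozzi \cite{CM}. Let $W$ be the space of functions on $\cM$ spanned by $1$, $\theta$ and the linear functions. For $f\in W$ put
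\[
\|f\|_r^2=\int_{L_{-r^2}}f^2\rho .
\]
By \eqref{eq:mono} this is non-decreasing in $r$, and it vanishes for all large $r$ only if $f=0$. As $W$ is finite dimensional, $\|\cdot\|_r$ is a norm for large $r$.

\begin{lemma}\label{lem:limits}
Let $r_i\to\infty$ and $f_i\in W$ with $\|f_i\|_{Rr_i}\leq C$. Along a subsequence the $f_i$, viewed on $\cM^{r_i}$, converge locally smoothly for $-R^2<t<0$ to a pair $\bar f$ of solutions of the heat equation on $\bar P_1$ and $\bar P_2$. For $0<\lambda<R$,
\[
\lim_{i\to\infty}\|f_i\|^2_{\lambda r_i}=\|\bar f\|_\lambda^2=\sum_{l=0}^\infty c_l\lambda^{2l},
\]
where $c_l\geq0$ is the contribution of the caloric polynomials of degree $l$.
\end{lemma}

\begin{proof}
Local convergence follows from interior estimates on the two sheets, and the series is the Hermite expansion. By \eqref{eq:mono} for $f_i^2$, the integrals $\iint(|\nabla f_i|^2+f_i^2|\bH-\bx^\perp/2t|^2)\rho$ are bounded. The first variation formula for the vector field $f^2\rho\,\bx$ reads
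\[
\frac1{2|t|}\int f^2|\bx|^2\rho=\int\Big(nf^2+2f\langle\nabla f,\bx\rangle+f^2\Big\langle\bH-\frac{\bx^\perp}{2t},\bx\Big\rangle\Big)\rho .
\]
So $\iint f_i^2|\bx|^2\rho$ is bounded on compact time intervals, and no mass escapes to infinity. The squared norms thus converge in $L^1_{\rm loc}(d\lambda)$. They are monotone and the limit is continuous, so they converge pointwise.
\end{proof}

\begin{lemma}\label{lem:three}
For each non-integer $\beta>0$ there is $r_\beta$ such that, for $r\geq r_\beta$ and $f\in W\setminus\{0\}$, the inequality $\|f\|_{2r}\geq2^\beta\|f\|_r$ implies $\|f\|_{4r}>2^\beta\|f\|_{2r}$.
\end{lemma}

\begin{proof}
Otherwise Lemma~\ref{lem:limits} gives a limit with $\sum c_l4^l=1$, $\sum c_l\leq4^{-\beta}$ and $\sum c_l16^l\leq4^\beta$. Then $\sum c_l4^l(4^{\beta-l}+4^{l-\beta}-2)\leq0$. Every bracket is positive, so this is impossible.
\end{proof}

From now on $r$ runs through powers of $2$. By Lemma~\ref{lem:three}, for $f\neq0$ the ratio $\|f\|_{2r}/\|f\|_r$ eventually stays on one side of each $2^\beta$. It therefore tends to a limit $2^{\deg f}$, and $0\leq\deg f\leq1$ because $\|f\|_r=O(r)$. Any limit of $f/\|f\|_r$ has norm $\lambda^{\deg f}$ at $\lambda=1,2,4$, so it is homogeneous. Hence $\deg f\in\{0,1\}$.

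\begin{lemma}\label{lem:basis}
Let $W'\subset W$ be a subspace whose non-zero elements all have degree $l$. Given $r_i\to\infty$, bases of $W'$ which are orthonormal for $\|\cdot\|_{r_i}$ subconverge to an orthonormal family of homogeneous pairs of degree $l$. In particular, every element of degree $0$ lies in $\Span\{1,\theta\}$.
\end{lemma}

\begin{proof}
We claim that $\|f\|_{2r}/\|f\|_r\to2^l$ uniformly on $W'\setminus\{0\}$. For non-integer $\beta>l$ and $r\geq r_\beta$, the ratio is less than $2^\beta$ by Lemma~\ref{lem:three}. It is always at least $1$. If $0<\beta<l$, the subsets of a unit sphere of $W'$ on which the ratio exceeds $2^\beta$ are open, increase with $r\geq r_\beta$, and cover the sphere. The claim follows by compactness.

Lemma~\ref{lem:limits} and polarisation now give the first assertion. The elements of degree $0$, together with $0$, form the subspace $\{\|f\|_r=O(r^{1/2})\}$. It contains $1$ and $\theta$, and its dimension is at most that of the space of pairs of constants, which is two.
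\end{proof}

\subsection{The intersection argument}
Let $V_0$ be the space of real linear functions on $\CC^n$ whose restrictions to $\cM$ lie in $\Span\{1,\theta\}$. The next lemma takes the place of the linking argument of \cite{LSS}.

\begin{lemma}\label{lem:close}
For large $r$ there are points $p_r,q_r$, one on each sheet of $L_{-r^2}$, with $|p_r|=o(r)$ and $|p_r-q_r|\leq C$. If all functions in $V_0$ are constant on $\cM$, then $p_r=q_r$ in $\CC^n$.
\end{lemma}

\begin{proof}
Let $V_1$ be a complement of $V_0$ in the linear functions. Its non-zero elements have degree $1$. Given $r_i\to\infty$, take bases $(f_i^a)$ of $V_1$ as in Lemma~\ref{lem:basis}. They subconverge to linearly independent pairs $(\bar f_1^a,\bar f_2^a)$ of linear functions. On the product of the two sheets of $\cM^{r_i}$ at time $-1$, the maps $(p,q)\mapsto(f_i^a(p)-f_i^a(q))_a$ converge locally in $C^1$ to the linear map $(\bar f^a_1(p)-\bar f^a_2(q))_a$ on $\bar P_1\times\bar P_2$. This map is surjective, so the approximating maps have zeros tending to the origin.

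Hence, for all large $r$, there are points $p_r,q_r$ of size $o(r)$ at which all functions in $V_1$ agree. The functions in $V_0$ are bounded on $\cM$, and the lemma follows.
\end{proof}

\begin{proposition}\label{prop:rate}
The blow-down of $\cM$ is unique, and $V_0$ is the space of linear functions vanishing on $P_1+P_2$.
\end{proposition}

\begin{proof}
For large $r$, the flow $\cM^r$ in $B_{10}\times[-20,-\frac18]$ consists of two graphs over subspaces, which tend to zero in every $C^l$ norm. By Lemma~\ref{lem:close} at the scales $r$ and $r/2$, there are points $p,p'=o(1)$ such that both sheets pass within $C/r$ of $p$ at time $-1$, and within $C/r$ of $p'$ at time $-\frac14$.

Each sheet contributes at least $1-C\lambda-C/(r\lambda)$ to the Gaussian density ratio at $(p,-1)$ at a small scale $\lambda$. For $\lambda=r^{-1/2}$ the ratio is thus at least $2-Cr^{-1/2}$. The same holds at $(p',-\frac14)$. Since the entropy is $2$, \eqref{eq:mono} shows that
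\[
2(t+1)\bH-(\bx-p)^\perp\qquad\text{and}\qquad2(t+\tfrac14)\bH-(\bx-p')^\perp
\]
have $L^2$ norm at most $Cr^{-1/4}$ on $B_{10}\times[-20,-2]$. Eliminating $\bH$, we get the same bound for $(\bx-c(t))^\perp$, where $c(t)=o(1)$ is affine in $t$.

Write one sheet as a graph $y(x,t)$, and let $c=(c_x,c_y)$. The function
\[
F=y-c_y-(x-c_x)\cdot D_xy
\]
is $O(r^{-1/4})$ in $L^2$ and bounded in every $C^l$. By interpolation it is $O(r^{-1/8})$ in $C^3$ on $\{|x|\leq5\}\times[-19,-3]$. We have $D_x^2F=-D_x^2y-(x-c_x)\cdot D_x^3y$, and so
\[
D_x^2y(x,t)=-\int_0^1D_x^2F\big(c_x+\lambda(x-c_x),t\big)\,d\lambda .
\]
Hence $D_x^2y$ and $D_x^3y$ are $O(r^{-1/8})$. By the equation $y_t=g^{ab}y_{ab}$, so is $D_xy_t$. The tangent planes of each sheet therefore oscillate by at most $Cr^{-1/8}$ on this region. In $\cM$ the regions for $r$ and $2r$ overlap. Summing over scales, we find that the tangent planes of the $j$-th sheet lie within $Cr^{-1/8}$ of a fixed plane, which must be $P_j$. This proves uniqueness.

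Let $f$ be linear and zero on $P_1+P_2$. Its gradient along these regions of $\cM$ is $O(r^{-1/8})$. If $\deg f=1$, the gradient of $f/\|f\|_r$ on $\cM^r$ is $O(r^{7/8}/\|f\|_r)=o(1)$. But this function subconverges to a non-zero pair of linear functions. So $f\in V_0$. Conversely, a linear function which is bounded on $\cM$ vanishes on the blow-down.
\end{proof}

\begin{proposition}\label{prop:split}
Either Theorem~\ref{thm:main}(1) holds, or $m\geq1$ and, after a rigid motion and a rescaling,
\[
L_t=(L+t\be)\times\RR^{m-1}.
\]
Here $L\subset\CC^k\times\CC$, with $k=n-m$, is a connected translator with $\bH=\be^\perp$. The rescalings of $L+t\be$ converge locally smoothly for $t<0$ to planes $P_1'\times\RR\be$ and $P_2'\times\RR\be$ with distinct angles, where $P_1',P_2'\subset\CC^k$ are transverse.
\end{proposition}

\begin{proof}
Let $E=P_1\cap P_2$, so that $(P_1+P_2)^\perp=JE$. By Proposition~\ref{prop:rate} there are linear functionals $c_0,c_1$ on $E$ with
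\[
\langle\bx,Jv\rangle=c_0(v)+c_1(v)\theta\quad\text{on }\cM,\qquad\text{for all }v\in E.
\]
If $v\in\ker c_1$, then $Jv$ is normal to every $L_t$, so $v$ is tangent. By properness $\cM$ splits as $\cM'\times\ker c_1$.

Suppose that $c_1=0$. If $m=n$, then (1) holds trivially. Otherwise the two planes in the blow-down of $\cM'$ are transverse. By Lemma~\ref{lem:close}, $L_{t_0}$ has a double point $\bx_0$ for some $t_0$. Whenever this happens, the density at $(\bx_0,t_0)$ equals the entropy. By \eqref{eq:mono} the flow is then self-similar about $(\bx_0,t_0)$, so it equals $\bx_0+(P_1\cup P_2)$ for $t\leq t_0$. If the supremum of such $t_0$ were less than $T$, then at that time $\cM'$ would have a transverse double point, and this would persist for a short time. So the supremum is $T$, and (1) holds.

Suppose that $c_1\neq0$, and let $\be\in E$ be a unit vector orthogonal to $\ker c_1$. Rescaling, and changing the sign of $\be$ if necessary, we may assume that $c_1(\be)=-1$. Then $\bH=J\nabla\theta=\be^\perp$, and by properness $\cM'$ is the flow $L+t\be$. Each component of $L$ has Gaussian density at least $1$ at $-\infty$, with equality only for a plane. So if $L$ is disconnected, (1) holds.
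\end{proof}

\section{Uniqueness of the translator}\label{s:unique}

In this section $L$ is the connected translator of Proposition~\ref{prop:split}, with $k\geq1$, and we write $P_j=P_j'\times\RR\be$. We apply a unitary transformation of $\CC^k$, add a multiple of $\pi$ to $\theta$, and translate in $w$, so that
\[
P_1'=\RR^k,\quad P_2'=\diag(e^{-i\bar\phi_1},\dots,e^{-i\bar\phi_k})\RR^k,\quad\theta_1=0,\quad\theta_2=\alpha>0,\quad\theta=-w,
\]
where $\bar\phi_j\in(0,\pi)$. Since $\alpha$ is a Lagrangian angle of $P_2$, there is an integer $\mu\geq1$ with
\begin{equation}\label{eq:mu}
\alpha+\bar\phi_1+\dots+\bar\phi_k=\mu\pi .
\end{equation}
Lemma~\ref{lem:setup} and the strong maximum principle give $0<\theta<\alpha$.

\subsection{Behaviour at infinity}
The natural barrier on $L$ is
\[
b=e^{-(s+|\bx|)/2}.
\]
For a unit vector $v$ and $\xi=-(\be+v)/2$ we have $\cL e^{\langle\xi,\bx\rangle}\leq(|\xi|^2+\langle\xi,\be\rangle)e^{\langle\xi,\bx\rangle}=0$. The function $b$ is the minimum of these exponentials, so $\cL b\leq0$ away from $\bx=0$.

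\begin{lemma}\label{lem:ends}
After a translation in $\CC^k$, at every point of $L$ there is $j\in\{1,2\}$ such that
\begin{equation}\label{eq:decay}
|\theta-\theta_j|+\dist(z,P_j')+|TL-P_j|\leq C(1+|\bx|)^2\,b,
\end{equation}
where the planes are oriented by their angles. Moreover,
\begin{equation}\label{eq:lower}
\min\{\theta,\alpha-\theta\}\geq e^{-C(1+|\bx|^2)}.
\end{equation}
\end{lemma}

\begin{proof}
\emph{Step 1.} We claim that as $s+|\bx|\to\infty$ on $L$, the curvature tends to zero and $(\theta,TL)$ approaches $\{(\theta_1,P_1),(\theta_2,P_2)\}$. Take such a sequence of points $\bx_i$, and let $r_i^2=|z|^2+|s|$ at $\bx_i$, so that $r_i\to\infty$. The point $(\bx_i-s_i\be,-s_i)$ lies on the flow. After rescaling by $r_i^{-1}$, it subconverges to a point $((z,0),t)$ with $|z|^2+|t|=1$. Where $s<0$ we have $s+|\bx|\leq(|z|^2+w^2)/2|s|$, so $t\leq0$.

If $t<0$, the claim follows from the smooth convergence. If $t=0$, then $(z,0)\notin P_1\cap P_2$. The Gaussian density ratios near this point, at a small fixed scale, are then eventually below $1+\eps(n)$. White's theorem gives uniform estimates near the point, and the claim follows again.

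So for a large constant $A$, the region $\cR=\{s+|\bx|>A\}$ of $L$ has bounded curvature. It is a disjoint union of open sets $\cR_1,\cR_2$, with $(\theta,TL)$ close to $(\theta_j,P_j)$ on $\cR_j$.

\emph{Step 2.} Choose $C$ so that $|\theta-\theta_j|<Cb$ on $\partial\cR_j$. Let $g\geq0$ be smooth and convex, with zero set $(-\infty,0]$. Then $g(|\theta-\theta_j|-Cb)$, extended by zero outside $\cR_j$, is a bounded subsolution of the heat equation on the flow. By \eqref{eq:limit} its Gaussian integrals tend to zero as $t\to-\infty$, so it vanishes by \eqref{eq:mono}. Thus $|\theta-\theta_j|\leq Cb$ on $\cR_j$. Interior estimates give $|\bH|=|\nabla\theta|\leq Cb$ where $s+|\bx|>A+2$.

\emph{Step 3.} Let $\bx_0\in\cR_j$ be a point at which $(1+|\bx_0|)b(\bx_0)$ is small. Let $\bx(\lambda)$, $\lambda\geq0$, be the integral curve of $\be^\top=\be-\bH$ starting at $\bx_0$. Along the ray $\bx_0+\lambda\be$, the function $s+|\bx|$ is non-decreasing, starts at a value at most $2|\bx_0|$, and is at least $2\lambda-2|\bx_0|$. Hence
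\[
\int_0^\infty b(\bx_0+\lambda\be)\,d\lambda\leq(1+2|\bx_0|)\,b(\bx_0).
\]
By Step 2 and a continuity argument, the curve stays in $\cR_j$ and within distance $1$ of the ray. Moreover $\bx(\lambda)-\lambda\be$ converges to a point $\bx_\infty$ with $|\bx_\infty-\bx_0|\leq C(1+|\bx_0|)b(\bx_0)$.

The points $\bx(\lambda)-\lambda\be$ lie on the $j$-th sheet of the flow at time $-\lambda$. In $B_{\sqrt\lambda}$ this sheet is a graph over $P_j$ whose slope tends to zero. So all the points $\bx_\infty$ arising from $\cR_j$ lie in a single translate of $P_j$. Since $P_1'$ and $P_2'$ are transverse, after a translation in $\CC^k$ these two translates project to $P_1'$ and $P_2'$. The translation changes $b$ by a bounded factor.

We obtain $\dist(z,P_j')\leq C(1+|\bx|)^2b$ on $\cR_j$, the estimate being trivial where $(1+|\bx|)b$ is not small. The linear functions vanishing on $P_j$ are $\cL$-harmonic, so interior estimates give the bound on $TL$ where $s+|\bx|>A+2$. On the rest of $L$, \eqref{eq:decay} is trivial.

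\emph{Step 4.} Let $\bx_0\in L$, and apply \eqref{eq:mono} to $f=\alpha-\theta$ with centre $(\bx_0,0)$. By \eqref{eq:limit} the right-hand side tends to $\alpha$ as $t_1\to-\infty$. Parametrising $L_t$ by $\bx+t\be$ with $\bx\in L$, and using $\bH=\be^\perp$, we get
\[
\theta(\bx_0)\geq\int_{-2}^{-1}\!\int_L(\alpha-\theta)\Big|\frac{\bH}2-\frac{(\bx-\bx_0)^\perp}{2t}\Big|^2\rho_{\bx_0,0}(\bx+t\be,t)\,dt .
\]
For every vector $v$ we have $\int_{-2}^{-1}|\bH-v/t|^2dt\geq c|\bH|^2$. Restricting to a fixed compact piece of $L$ on which $\bH\not\equiv0$ gives the lower bound for $\theta$. For $\alpha-\theta$, take $f=\theta$.
\end{proof}

\subsection{The calibration argument}
Since $\theta=-w$, the closed form $\Re(e^\zeta\Omega)$ restricts to $e^s\,d\mathrm{Vol}$ on $L$. This weighted calibration of translators is well known; see \cite{Su}. We compare it with a second one, built from the following result of Nance \cite{Nance} (see also \cite{Lawlor,Harvey}): for any unit imaginary quaternions $u_1,\dots,u_l$, the form
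\begin{equation}\label{eq:Nance}
\Re\big[(dx_1-u_1dy_1)\wedge\dots\wedge(dx_l-u_ldy_l)\big]
\end{equation}
on $\CC^l$ has comass one.

\begin{proposition}\label{prop:index}
We have $\mu=1$ in \eqref{eq:mu}.
\end{proposition}

\begin{proof}
Suppose that $\mu\geq2$. In the sphere of unit quaternions, the geodesic $e^{it}$, $0\leq t\leq\mu\pi$, has an interior conjugate point. So there are shorter curves from $1$ to $(-1)^\mu$ which are arbitrarily $C^1$-close to it. Since $\bar\phi_j<\pi$, on such a curve we can choose points $1=g_0,g_1,\dots,g_k$, in this order, with $\dist(g_{j-1},g_j)=\bar\phi_j$. By \eqref{eq:mu} the rest of the curve has length less than $\alpha$. Hence $\dist(g_k,(-1)^\mu)=\lambda\alpha$ with $0\leq\lambda<1$. This gives unit imaginary quaternions $u_1,\dots,u_k,u$ with
\begin{equation}\label{eq:polygon}
e^{\bar\phi_1u_1}\cdots e^{\bar\phi_ku_k}\,e^{\lambda\alpha u}=(-1)^\mu .
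\end{equation}
Writing $z_j=x_j+iy_j$, define closed forms
\begin{gather*}
\Phi=\Re\big[(dx_1-u_1dy_1)\wedge\dots\wedge(dx_k-u_kdy_k)\wedge d(e^{s-\lambda uw})\big],\\
\Xi=\Re(e^\zeta\Omega)-\Phi,
\end{gather*}
and define $\delta$ on $L$ by $\Xi|_L=\delta e^s\,d\mathrm{Vol}$.

At each point, $e^{-s}\Phi$ is the pull-back of a form \eqref{eq:Nance} under the map $(z,s,w)\mapsto(z,s,\lambda w)$ followed by a rotation of the last factor. The Jacobian of this map on $TL$ is $(1-(1-\lambda^2)|\nabla w|^2)^{1/2}$, and $|\nabla w|=|\bH|$. Therefore
\begin{equation}\label{eq:delta}
\delta\geq\tfrac12(1-\lambda^2)|\bH|^2 .
\end{equation}
At $w=0$, the form $e^{-s}\Phi$ takes the value $1$ on $P_1$. The orientation of $P_2$ is $(-1)^\mu$ times that of the basis formed by the vectors $e^{-i\bar\phi_j}\partial_{x_j}$ and $\be$. So by \eqref{eq:polygon}, at $w=-\alpha$ the form $e^{-s}\Phi$ takes the value $1$ on $P_2$. Since $e^sb\leq1$, \eqref{eq:decay} now gives
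\begin{equation}\label{eq:deltagrowth}
\delta e^s\leq C(1+|\bx|)^2 .
\end{equation}

The Lie derivative of $\Xi$ along $\be$ is $\Xi$, so $\Xi=d(\iota_\be\Xi)$. To estimate this primitive, suppose that a form of comass at most one takes the value $1-\delta$ on a plane. By rotating one tangent vector towards a unit normal, one sees that the contraction of the form with that normal has norm at most $(1-(1-\delta)^2)^{1/2}\leq\sqrt{2\delta}$ on the plane. We apply this to $e^{-s}\Phi$, and with $0$ in place of $\delta$ to $e^{-s}\Re(e^\zeta\Omega)$. Using $\be=\be^\top+\bH$ and \eqref{eq:delta}, we get
\[
\big|(\iota_\be\Xi)|_L\big|\leq e^s\big(\delta+|\bH|\sqrt{2\delta}\big)\leq C\delta e^s .
\]
Let $\varphi=\exp(-\eps\sqrt{1+|\bx|^2})$. By \eqref{eq:deltagrowth} and the area bounds we may apply Stokes' theorem, which gives
\[
\int_L\varphi\,\delta e^s=-\int_Ld\varphi\wedge\iota_\be\Xi\leq C\eps\int_L\varphi\,\delta e^s<\infty .
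\]
Taking $\eps$ small, we find $\delta=0$, and so $\bH=0$. This is impossible, since $L$ is connected and $\theta$ is not constant.
\end{proof}

\subsection{A subsolution}
We now know that $\sum\bar\phi_j=\pi-\alpha<\pi$. Choose $a_1,\dots,a_k$ in \S\ref{ss:JLT} so that $\phi_j(+\infty)=\bar\phi_j$. Then $\vartheta$ ranges over $(0,\alpha)$, so we can evaluate $\tau,r_j,\phi_j,\gamma_j,\psi$ at $\vartheta=\theta$ and obtain functions on $L$. Define $p:L\to\RR^k$ by
\[
p_j=\Im\big(\overline{\gamma_j(\theta)}\,z_j\big).
\]
These functions vanish on the model $\Sigma$. The next result is a pointwise computation, which uses only the translator equation and $0<\theta<\alpha$.

\begin{proposition}\label{prop:subsolution}
We have $\cL|p|^2\geq0$.
\end{proposition}

\begin{proof}
Since $\cL\theta=\cL z_j=0$,
\begin{equation}\label{eq:Lp}
\cL p_j=2\Im\big(\bar\gamma_j'\langle\nabla\theta,\nabla z_j\rangle\big)+|\nabla\theta|^2\Im(\bar\gamma_j''z_j).
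\end{equation}
Also $\frac12\cL|p|^2=|\nabla p|^2+p\cdot\cL p$. So we may work at a point where $p\neq0$ and $\nabla\theta\neq0$.

Choose an orthonormal frame $e_0,\dots,e_k$ of $TL$ with $e_0=\nabla\theta/|\nabla\theta|$ and $ds(e_a)=0$ for $a\geq2$. Since $w=-\theta$, we have $dw(e_a)=0$ for $a\geq1$. Multiply the $j$-th coordinate of $\CC^k$ by the value of $e^{i\phi_j}$ at our point, and write $e_a=(Z_a,\zeta_a)\in\CC^k\times\CC$ in the new coordinates. Then $\zeta_1$ is real and $\zeta_2=\dots=\zeta_k=0$. The frame is unitary, and its determinant is $\pm e^{i\psi}$ because $\theta+\sum\phi_j=\psi$. Put
\begin{gather*}
R=\diag(r_j),\qquad Q=R^{-1}p,\qquad h=\frac{|\nabla\theta|}{\sin\psi},\\
B=\big(|Q|^2\tr R^{-2}-|R^{-1}Q|^2\big)^{1/2}.
\end{gather*}
Substituting \eqref{eq:ODE} into \eqref{eq:Lp} gives
\begin{equation}\label{eq:pLp}
p\cdot\cL p=-2h\,\Im\big(e^{-i\psi}\,Q\cdot Z_0\big)+h^2\big(|Q|^2+B^2\big),
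\end{equation}
where the dot product is complex bilinear. We claim that
\begin{equation}\label{eq:claim}
\big|\Im(e^{-i\psi}\,Q\cdot Z_0)\big|\leq B\,|\nabla p| .
\end{equation}

Expanding the vector $(Q,0)$ in the unitary frame, we find
\[
\det\big(e_1,\dots,e_k,(Q,0)\big)=\pm e^{i\psi}\,Q\cdot\overline{Z_0}.
\]
The last row of this matrix is $(\zeta_1,0,\dots,0)$, and $\zeta_1\in[-1,1]$. Hence the left side of \eqref{eq:claim} is at most $|\Im\det(Z_2,\dots,Z_k,Q)|$. This is zero if $k=1$.

For $k\geq2$, let $Z$ be the matrix with columns $Z_2,\dots,Z_k$. Let $\Pi:\RR^k\to Q^\perp\cong\RR^{k-1}$ be the orthogonal projection, extended complex linearly. Then $\det(Z,Q)=\pm|Q|\det(\Pi Z)$. The square matrix $\Pi Z$ has operator norm at most $1$. So does every matrix on the segment from $\Pi Z$ to its complex conjugate, and hence so does the adjugate of every such matrix. Integrating the derivative of $\det$ along the segment gives
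\[
|\Im\det(\Pi Z)|\leq\|\Pi\Im Z\|_1\leq\|\Pi R^{-1}\|_2\,\|R\Im Z\|_2,
\]
where $\|\cdot\|_1$ is the trace norm and $\|\cdot\|_2$ the Hilbert--Schmidt norm. Now $|Q|\,\|\Pi R^{-1}\|_2=B$. For $a\geq1$ we have $d\theta(e_a)=0$, and so $R\Im Z_a=dp(e_a)$. This proves \eqref{eq:claim}.

Combining \eqref{eq:pLp} and \eqref{eq:claim}, we conclude that
\[
\tfrac12\cL|p|^2\geq\big(|\nabla p|-hB\big)^2+h^2|Q|^2\geq0.\qedhere
\]
\end{proof}

\begin{proposition}\label{prop:JLT}
The translator $L$ is a translate of $\Sigma$.
\end{proposition}

\begin{proof}
The formula for $q$ gives $\min\{\vartheta,\alpha-\vartheta\}\leq Ce^{-\tau^2/2}$. By \eqref{eq:lower} it follows that $r_l\leq C(1+|\bx|)$ on $L$ for each $l$. Since the derivatives $\phi_l'$ are bounded, \eqref{eq:decay} gives
\[
|p|\leq C(1+|\bx|)\big(\dist(z,P_j')+|\theta-\theta_j|\,|z|\big)\leq C(1+|\bx|)^4\,b .
\]
Thus $e^s|p|^2\leq C(1+|\bx|)^8e^{-|\bx|}$, which tends to zero at infinity. We also have $\cL e^{-s}=(|\nabla s|^2-1)e^{-s}\leq0$. So for each $\eps>0$, the function $|p|^2-\eps e^{-s}$ is a subsolution which is negative outside a compact set. By the maximum principle it is nowhere positive. Hence $p=0$.

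We can therefore write $z_j=x_j\gamma_j(\theta)$, with smooth real functions $x_j$ on $L$. As $\Im(\bar\gamma_j\gamma_j')=-1$ and $w=-\theta$, the Lagrangian condition becomes
\[
d\big(s+\tfrac12|x|^2\big)\wedge d\theta=0 .
\]
Near a point where $d\theta\neq0$, it follows that $s+\frac12|x|^2=f(\theta)$ for some function $f$, and that $(x,\theta)$ are coordinates on $L$. By \eqref{eq:ODE}, in these coordinates
\[
\Omega|_L=\gamma_1\cdots\gamma_k\bigg(f'+\cot\psi-\frac{e^{i\psi}}{\sin\psi}\Big(1+\sum_j\frac{x_j^2}{r_j^2}\Big)\bigg)\,dx_1\wedge\dots\wedge dx_k\wedge d\theta .
\]
The coefficient has argument $\theta$ modulo $\pi$, and $\gamma_1\cdots\gamma_k$ has argument $\theta-\psi$. So the real number $f'+\cot\psi$ lies in $e^{i\psi}\RR$, and must vanish. By \eqref{eq:ODE} this says that $d(s+\frac12|x|^2-\frac12\tau^2)=0$ wherever $d\theta\neq0$.

Such points are dense, by unique continuation for $\cL\theta=0$. Hence $s+\frac12|x|^2-\frac12\tau^2$ is a constant $c$, and $L$ maps into $\Sigma+c\be$. This map is a proper local diffeomorphism from a connected manifold to a copy of $\RR^{k+1}$, so it is a diffeomorphism.
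\end{proof}

\section{Proof of Main Theorem}

It remains to assemble the results of Sections~\ref{s:heat} and~\ref{s:unique}.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Suppose that (1) does not hold. By Proposition~\ref{prop:split} we have $m\geq1$, and $\cM$ is the product of $\RR^{m-1}$ with a connected translator $L\subset\CC^{n-m+1}$ of non-constant angle. If $m=n$, then $L$ is a translating plane curve other than a line, so it is the grim reaper. If $m<n$, then $L$ is a Joyce--Lee--Tsui translator by Propositions~\ref{prop:index} and~\ref{prop:JLT}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:entropy}]
By Allard's regularity theorem \cite{Allard}, there is $\delta_n\in(0,1]$ such that every $n$-dimensional stationary integral cone in $\CC^n$ of density less than $1+\delta_n$ is a plane. For the cones which occur in blow-downs in $\CC^2$ we can take $\delta_2=1$. Indeed, their tangent planes are complex lines for another orthogonal complex structure, so they are unions of planes.

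The entropy bound implies a bound on the area ratios, so the flow has a blow-down. If this carries a single angle $\theta_1$, then \eqref{eq:mono} with $f=(\theta-\theta_1)^2$ shows that $\theta$ is constant, and the flow is static. Otherwise the blow-down contains at least two cones, whose densities are at least $1$ and add up to less than $2+\delta_n$. So there are exactly two, both are multiplicity one planes, and Theorem~\ref{thm:main} applies.
\end{proof}

\end{document}
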